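\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Inflation of Hermitian forms]{Inflation of Hermitian forms and the poles of the twisted symmetric square $L$-function}
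\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tau$ be a unitary cuspidal automorphic representation of $\GL_n$ over a number field, and let $\chi$ be a unitary Hecke character. We prove that the completed symmetric square and exterior square $L$-functions of $\tau$, twisted by $\chi$, have no poles inside the critical strip. When $\tau^{\vee}\cong\tau\otimes\chi$, we also show that their root numbers are equal to $1$. The proof inflates the inner product of each local component of $\tau$ to a Hermitian form on an induced representation of a general spin group. We follow this form to the Langlands quotient and determine its sign there by means of Whittaker functionals. Neither the Ramanujan conjecture nor the endoscopic classification is used. As a corollary, the completed adjoint $L$-function of a globally generic cuspidal representation of $\GSpin_{2m+1}$ is entire.
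\end{abstract}
\maketitle

\section{Introduction}\label{section:introduction}
Let $\tau$ be a unitary cuspidal automorphic representation of $\GL_n(\A)$, where $n\geq2$ and $\A$ is the ring of ad\`eles of a number field $k$. Let $\chi$ be a unitary Hecke character and let $R$ be either $\Sym^2$ or $\wedge^2$. Consider the completed $L$-function
\begin{align}\label{eq:completed}
\Lambda(s,\tau,R\otimes\chi)=\prod_vL(s,\tau_v,R\otimes\chi_v),
\end{align}
the product being over all places of $k$. Shahidi \cite{Sh90} proved that it is meromorphic and has a functional equation. According to the conjectures of Langlands, it should have no poles in $0<\re s<1$. We call $\tau$ $\chi$-self-dual if $\tau^{\vee}\cong\tau\otimes\chi$.

For $n=2$ and $R=\Sym^2$, the poles were determined by Shimura \cite{Shim} and by Gelbart and Jacquet \cite{GJ}. The integral representation was extended to $n=3$ by Patterson and Piatetski-Shapiro \cite{PPS}, and to all $n$ by Bump and Ginzburg \cite{BG}. Takeda \cite{Tk1,Tk2} allowed an arbitrary $\chi$, and proved the expected holomorphy for the \emph{partial} $L$-function. Yamana \cite{Y} developed the local theory of these integrals. For the exterior square see \cite{JS90,Belt,MS}. Holomorphy of the partial $L$-function does not imply that of \eqref{eq:completed}: as long as $\tau_v$ is not known to be tempered, the omitted factors may have poles in the strip.

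Two general results on \eqref{eq:completed} itself are available. Kim \cite{Kim1,Kim2} showed that it is entire when $\tau$ is not self-dual, up to the obvious shift of $s$, and his argument applies to any $\chi$. Grbac \cite{Gr} deduced the self-dual case with $\chi=1$ from Arthur's classification \cite{Ar}; see also \cite{GS}. Twisting $\tau$ changes $\chi$ by a square, so this covers all $\chi$ which are squares, and thereby all odd $n$. There remain the $\chi$-self-dual representations with $n$ even and $\chi$ not a square. For these we know of no earlier proof for $R=\Sym^2$ and any $n\geq4$. The case $n=4$ includes the adjoint $L$-function of $\mathrm{GSp}_4$.

Our main result settles the problem for all $n$ and $\chi$.
\begin{theorem}\label{theorem:poles}
Consider the two functions $\Lambda(s,\tau,\Sym^2\otimes\chi)$ and $\Lambda(s,\tau,\wedge^2\otimes\chi)$.
\begin{enumerate}
\item If $\tau$ is not $\chi|\cdot|^{it}$-self-dual for any $t\in\R$, both are entire.
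\item If $\tau$ is $\chi$-self-dual, one of them is entire, and the other has simple poles at $s=0,1$ and no further poles. Both have root number $1$.
\end{enumerate}
\end{theorem}
Replacing $\chi$ by $\chi|\cdot|^{it}$ translates $s$, hence these cases are exhaustive. The first part is essentially Kim's. The proof of the second does not use the trace formula, even for $\chi=1$.

Our strategy has a parallel in the work of Kaplan \cite{Kap} on the local symmetric square $L$-function. He began with an invariant trilinear form on a representation of $\GL_n$ and two exceptional representations. By integrating over the Siegel flag variety, he inflated it to an induced representation of $\GSpin_{2n+1}$. He then used Whittaker functionals to locate the inflated form: the tensor product of two exceptional representations has none, so in the supercuspidal case the form passes to the Langlands quotient. The Langlands--Shahidi theory turned this into a statement about poles. We take three analogous steps with a different invariant form, namely the inner product. This form inflates at every real point, rather than at a single one, and the Whittaker functionals will now determine its \emph{sign} on the Langlands quotient.

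In more detail, let $F$ be a local field of characteristic $0$. Put $G=\GSpin_{2n+1}$ if $R=\Sym^2$ and $G=\GSpin_{2n}$ if $R=\wedge^2$, and let $Q<G$ be the Siegel parabolic subgroup. For an irreducible unitary generic representation $\tau$ of $\GL_n(F)$ and a unitary character $\chi$ of $F^*$, set
\begin{align*}
\I(\tau,s)=\Ind_{Q(F)}^{G(F)}(\tau|\det|^{s/2}\otimes\chi^{-1})
\end{align*}
(normalized induction). Assume that $\tau$ is $\chi$-self-dual, and that $n$ is even if $R=\wedge^2$. Shahidi's normalized intertwining operator $\N(s)$ then maps $\I(\tau,s)$ to $\I(\tau,-s)$. For real $s$, the inner product $(\,,)$ of $\tau$ inflates to the invariant form
\begin{align}\label{eq:inflated form}
\mathcal{B}_s(f,f')=\int_{Q(F)\backslash G(F)}\big((\N(s)f)(g),f'(g)\big)\,dg,\qquad f,f'\in\I(\tau,s).
\end{align}
\begin{theorem}\label{theorem:inflation}
For every $s\geq0$ the form $\mathcal{B}_s$ is well defined and Hermitian, and there is $f$ such that $\mathcal{B}_s(f,f)>0$.
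\end{theorem}
Here is how Theorem~\ref{theorem:poles} follows. A pole $s_0\in(0,1)$ of \eqref{eq:completed} is a pole of an Eisenstein series on $G(\A)$, and the residue of the global intertwining operator is positive semi-definite. By Theorem~\ref{theorem:inflation}, once the root number is known to be $1$, the residue of \eqref{eq:completed} at $s_0$ is positive. The same holds at $1-s_0$. But according to the functional equation, these two residues have opposite signs.

Positivity of residues was first used in this way by Lapid and Rallis \cite{LR}, whose work is the closest to ours. They treated classical groups, and compared the sign of the local form at the endpoint ($s=1$ in our coordinate) with its sign at $s=0$. They deduced the non-negativity of symplectic central values, and the assertion on root numbers for $\chi=1$. Our computation of the root numbers follows theirs. To exclude poles we need the sign throughout $(0,1)$. In this interval $\I(\tau,s)$ may be reducible when $\tau$ is not tempered, and $\mathcal{B}_s$ may vanish on the generic constituent.

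We obtain the sign from a result which holds for every split group. The notation is explained in Section~\ref{section:preliminaries}.
\begin{theorem}\label{theorem:sign}
Let $G$ be a split connected reductive group over $F$, $L$ a standard Levi subgroup and $\delta$ a generic square-integrable representation of $L$. Let $\nu\in\fa_L^*$ and $w\in W(L)$ satisfy
\begin{align*}
wL=L,\qquad w^2=1,\qquad w\delta\cong\delta,\qquad w\nu=-\nu.
\end{align*}
If the normalized operator $\N(w,\delta,\cdot)$ is holomorphic at $\nu$, then the Hermitian form $\langle\N(w,\delta,\nu)f,f'\rangle$ on $I(\delta,\nu)$ takes a positive value.
\end{theorem}
For Archimedean $F$ this follows quickly from Vogan's theory of lowest $K$-types. For $p$-adic $F$ we construct a substitute for the lowest $K$-type, out of Whittaker functionals and the trace Paley--Wiener theorem. The deformation of signatures which we then use is due to Vogan \cite{V84}. It was adapted to $p$-adic groups by Barbasch and Moy \cite{BM}; see also \cite{BC}.

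Section~\ref{section:preliminaries} collects notation and the results we quote. Theorem~\ref{theorem:sign} is proved in Section~\ref{section:sign}, and Theorems~\ref{theorem:inflation} and \ref{theorem:poles} in Section~\ref{section:inflation}. In Section~\ref{section:GSpin} we give two applications to general spin groups.

\section{Preliminaries}\label{section:preliminaries}

\subsection{General notation}\label{subsection:notation}
Let $F$ be a local field of characteristic $0$ with a nontrivial additive character $\psi$. We identify algebraic groups with their $F$-points. Let $G$ be a split connected reductive group with a fixed pinning, maximal torus $T_0$ and Weyl group $W$. The pinning and $\psi$ define a generic character of the standard maximal unipotent subgroup of each standard Levi subgroup. Whittaker functionals are always taken with respect to these characters, and $\Wh(V)$ is the space of such functionals on $V$. In the Archimedean case, representations are Casselman--Wallach and functionals are continuous.

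For a standard parabolic subgroup $P=LU$ put $\fa_L^*=X^*(L)\otimes\R\subset\fa_{T_0}^*$. Fix a $W$-invariant Euclidean norm on $\fa_{T_0}^*$. An element of $\fa_L^*$ is dominant if it lies in the closed positive chamber, and strictly dominant if it lies in the open one. For a representation $\pi$ of $L$ and $\nu\in\fa_{L,\C}^*$, let $\pi_{\nu}$ be the corresponding twist, and let $I(\pi,\nu)$ be the normalized induction of $\pi_{\nu}$ from $P$ to $G$. A superscript, as in $I^M$, indicates that $G$ is replaced by a Levi subgroup $M$.

Square-integrable and tempered representations are understood to be irreducible and unitary. If $\pi$ is unitary,
\begin{align*}
\langle f,f'\rangle=\int_{P\backslash G}(f(g),f'(g))\,dg
\end{align*}
is an invariant sesquilinear pairing between $I(\pi,-\overline{\nu})$ and $I(\pi,\nu)$. Positive constants coming from choices of measures in such pairings are irrelevant to us and will be ignored.

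\subsection{Standard modules}\label{subsection:standard}
A standard module is a representation $I(T,\nu)$, where $T$ is tempered and $\nu$ is real and strictly dominant. Its unique irreducible quotient is the Langlands quotient $J(T,\nu)$.

Let $\delta$ be a square-integrable representation of $L$ and assume $\re\nu$ is dominant. Inducing first to the centralizer of $\re\nu$, we see that $I(\delta,\nu)$ is a direct sum of standard modules. Denote by $I^0(\delta,\nu)$ the kernel of its projection onto the sum of their Langlands quotients.

For Archimedean $F$, let $K$ be a maximal compact subgroup. We will need the following theorem of Vogan (\cite{V79}, \cite{V81} Chapter~6).
\begin{lemma}\label{lemma:lowest K-types}
Assume $F$ is Archimedean. The lowest $K$-types of $I(\delta,0)$ have multiplicity one, and each irreducible summand of $I(\delta,0)$ contains one of them. If $\re\nu$ is dominant, none of them occurs in $I^0(\delta,\nu)$.
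\end{lemma}

Now let $F$ be non-Archimedean, and let $\mathcal{R}(G)$ be the Grothendieck group of representations of finite length. If $\pi$ is irreducible with cuspidal support $(L_0,\rho)$, the absolute value of the central character of $\rho$ is given by an element of $\fa_{L_0}^*$. Let $c(\pi)$ be the norm of this element. Define
\begin{align*}
\kappa(J(T,\nu))=c(T).
\end{align*}
Note that $c(T)$ is unchanged if we twist $T$ by a unitary character, or replace it with a summand of a representation unitarily induced from it.
\begin{lemma}\label{lemma:kappa}
Assume $F$ is non-Archimedean.
\begin{enumerate}
\item If $J'$ is an irreducible subquotient of the kernel of $I(T,\nu)\to J(T,\nu)$, then $\kappa(J')>c(T)$.
\item The function $\kappa$ takes finitely many values on each Bernstein component.
\item The standard modules form a basis of $\mathcal{R}(G)$. An irreducible representation $J$ is a linear combination of those $I(T,\nu)$ for which $c(T)\geq\kappa(J)$.
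\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:kappa}]
The central character of $T$ is unitary, whence $c(J(T,\nu))^2=c(T)^2+\|\nu\|^2$. Write $J'=J(T',\nu')$. By \cite{BW} (XI.2.13), $\nu-\nu'$ is a nonzero combination of simple roots with non-negative coefficients. Since $\nu'$ is dominant, $\|\nu'\|<\|\nu\|$. As $c(J')=c(J(T,\nu))$, we obtain (1). A Bernstein component of a Levi subgroup contains finitely many square-integrable representations up to unramified twists (\cite{Wa} Section~VIII.1), which gives (2). Part (3) follows from the Langlands classification, (1) and (2).
\end{proof}

\subsection{Normalized intertwining operators}\label{subsection:operators}
Let $W(L)$ be the set of $w\in W$ which map the simple roots of $L$ to simple roots. We represent $w$ by its Tits lift, which carries the pinning of $L$ to the pinning of the standard Levi subgroup $wL$.

An irreducible generic representation $\pi$ of $L$ will always be equipped with a nonzero Whittaker functional. The conjugate $w\pi$ acts on the same space and inherits the functional. Isomorphic generic representations are identified by the unique isomorphism which matches their functionals. Suppose $\pi$ is unitary, $w^2=1$ and $w\pi\cong\pi$. The square of the identification $w\pi\to\pi$ is a scalar preserving the functional, so it is the identity. Hence this identification is an isometry.

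Let $\delta$ be generic and square-integrable. The Jacquet integral $\Omega(\delta,\nu)$ is entire in $\nu$. For each $\nu$ it is nonzero and spans $\Wh(I(\delta,\nu))$, and it is compatible with induction in stages (see \cite{ShB} Chapter~3). Let $r_P$ be the adjoint representation of the dual group of $L$ on the Lie algebra of the dual unipotent radical. Using the local factors of Shahidi \cite{Sh90}, put
\begin{align*}
\Omega^{\natural}(\delta,\nu)=L(1,\delta_{\nu},r_P)\,\Omega(\delta,\nu).
\end{align*}
Our convention for $r_P$, as opposed to its contragredient, is the one in which the Casselman--Shalika formula says that $\Omega^{\natural}$ equals $1$ on the normalized unramified vector. The $L$-factors of generic tempered representations are holomorphic in $\re s>0$ (\cite{HO}; for Archimedean $F$ they are Artin factors).

For $w\in W(L)$, define $\N(w,\delta,\nu):I(\delta,\nu)\to I(w\delta,w\nu)$ to be the unique meromorphic family of intertwining operators satisfying
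\begin{align}\label{eq:normalization}
\Omega^{\natural}(w\delta,w\nu)\circ\N(w,\delta,\nu)=\Omega^{\natural}(\delta,\nu).
\end{align}
Let $r_w$ be the part of $r_P$ corresponding to the roots which $w$ makes negative. By Shahidi's formula for the local coefficient (\cite{Sh90} Theorem~3.5), $\N(w,\delta,\nu)$ is the standard intertwining integral multiplied by
\begin{align*}
\epsilon(0,\delta_{\nu},r_w,\psi)\,L(1,\delta_{\nu},r_w)\,L(0,\delta_{\nu},r_w)^{-1},
\end{align*}
up to a constant of absolute value $1$. It has the following properties (\cite{Sh90} Theorem~7.9, \cite{Sh85}).
\begin{enumerate}
\item[(N1)] $\N(w'w,\delta,\nu)=\N(w',w\delta,w\nu)\N(w,\delta,\nu)$. In particular $\N(w,\delta,\nu)$ is a product of operators induced from rank one, with one factor for each reduced root of the center of $L$ in $U$ which $w$ makes negative.
\item[(N2)] The operator is unitary for imaginary $\nu$. Hence in general, its adjoint is $\N(w^{-1},w\delta,-w\overline{\nu})$.
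\item[(N3)] It is holomorphic at $\nu$, if $\re\nu$ pairs non-negatively with the coroots of the roots in (N1).
\item[(N4)] If $\re\nu$ and $-\re w\nu$ are dominant, its kernel is $I^0(\delta,\nu)$.
\end{enumerate}
Regarding (N4), in this case the operator factors into an isomorphism, induced from the centralizer of $\re\nu$, followed by a nonzero multiple of the intertwining integral of the Langlands classification.

The next lemma is an observation of Zhang \cite{Z}.
\begin{lemma}\label{lemma:nonzero}
If $\N(w,\delta,\cdot)$ is holomorphic at $\nu$, then $\N(w,\delta,\nu)\neq0$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:nonzero}]
Choose $u\in W(L)$ and $u'\in W(wL)$ such that $\re u\nu$ and $-\re u'w\nu$ are dominant. By (N1),
\begin{align*}
\N(u'wu^{-1},u\delta,u\nu)=\N(u',w\delta,w\nu)\,\N(w,\delta,\nu)\,\N(u^{-1},u\delta,u\nu).
\end{align*}
The outer factors are holomorphic by (N3), and the left-hand side is nonzero by (N4).
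\end{proof}

\subsection{The general spin groups}\label{subsection:GSpin}
Let $R$ and $G$ be as in the introduction. The Siegel parabolic subgroup is $Q=MU_Q$, and we identify $M$ with $\GL_n\times\GL_1$ as in \cite{AS06}. For a representation $\tau$ of $\GL_n$ and a character $\chi$, put $\sigma=\tau\otimes\chi^{-1}$. Let $\varpi\in\fa_M^*$ correspond to $|\det|^{1/2}$, so that $\I(\tau,s)=I(\sigma,s\varpi)$. The representation $r_Q$ is irreducible, and
\begin{align*}
L(z,\sigma_{s\varpi},r_Q)=L(z+s,\tau,R\otimes\chi).
\end{align*}
The group $W$ acts by signed permutations. Changing the signs in a block $\GL_m$ replaces a representation $\pi$ of this block by $\pi^{\vee}\otimes\chi^{-1}$.

Let $w_0$ be the nontrivial element of $W(M)$. Then $w_0M=M$, unless $R=\wedge^2$ and $n$ is odd. When $w_0M=M$, we have $w_0\sigma\cong\sigma$ if and only if $\tau$ is $\chi$-self-dual.

\subsection{The $L$-functions}\label{subsection:L-functions}
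An irreducible unitary generic representation of $\GL_n(F)$ is fully induced,
\begin{align}\label{eq:generic unitary}
\tau=\delta_1|\det|^{e_1}\times\cdots\times\delta_d|\det|^{e_d},\qquad\tfrac12>e_1\geq\cdots\geq e_d>-\tfrac12,
\end{align}
where the $\delta_i$ are square-integrable (\cite{Td,V86}). The multiset of pairs $(\delta_i,e_i)$ is determined by $\tau$, and is stable under $(\delta_i,e_i)\mapsto(\delta_i,-e_i)$. The factors $L(s,\tau,R\otimes\chi)$ agree with the Artin factors (\cite{He,Sh85}). Thus
\begin{align}\label{eq:local factor}
L(s,\tau,R\otimes\chi)=\prod_iL(s+2e_i,\delta_i,R\otimes\chi)\prod_{i<j}L(s+e_i+e_j,\delta_i\times(\delta_j\otimes\chi)),
\end{align}
which has neither zeros nor poles in $\re s\geq1$.

Now let $\tau$ and $\chi$ be global. We have
\begin{align}
\Lambda(s,\tau\times(\tau\otimes\chi))&=\Lambda(s,\tau,\Sym^2\otimes\chi)\,\Lambda(s,\tau,\wedge^2\otimes\chi),\label{eq:factorization}\\
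\Lambda(s,\tau,R\otimes\chi)&=\epsilon_R(s)\,\Lambda(1-s,\tau^{\vee},R\otimes\chi^{-1}).\label{eq:functional equation}
\end{align}
Here $\epsilon_R(s)=\epsilon_R(1/2)C^{1/2-s}$ with $C>0$ (\cite{Sh90} Theorem~7.7), and $\epsilon_R(1/2)$ is the root number. The function $\Lambda(s,\tau\times\tau^{\vee})$ has a simple pole at $s=1$ \cite{JS81} and its root number is $1$ \cite{BH}.
\begin{lemma}\label{lemma:right of 1}
The function $\Lambda(s,\tau,R\otimes\chi)$ is holomorphic and nonzero in $\re s>1$. If $\tau$ is $\chi$-self-dual, it equals $\Lambda(s,\tau^{\vee},R\otimes\chi^{-1})$ and is positive on $(1,\infty)$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:right of 1}]
The partial $L$-function is holomorphic in $\re s>1$, by \cite{Tk1} for $\Sym^2$ and by \cite{JS90} for $\wedge^2$ (see also \cite{AS14}). By \eqref{eq:local factor}, so is the completed one. The left-hand side of \eqref{eq:factorization} has no zeros in this half-plane \cite{JS81}, hence neither factor vanishes there.

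If $\tau^{\vee}\cong\tau\otimes\chi$, then $L(s,\tau_v^{\vee},R\otimes\chi_v^{-1})=L(s,\tau_v,R\otimes\chi_v)$ for all $v$. Since $\tau_v$ and $\chi_v$ are unitary, these two factors are complex conjugates for real $s$. The parameters of each local factor are therefore stable under conjugation, and the product is positive for large real $s$. Having no zeros or poles on $(1,\infty)$, it is positive there.
\end{proof}

\section{The sign of the normalized form}\label{section:sign}
In this section $G$ is any split connected reductive group, and our goal is Theorem~\ref{theorem:sign}. The plan is to make $\nu$ dominant and deform it to $0$. At $0$ the normalization \eqref{eq:normalization} makes the form positive on the generic summand. We need a numerical invariant of the form which records this, and which does not change at points of reducibility. For Archimedean $F$ it is the sign on a lowest $K$-type. For non-Archimedean $F$ it is a combination of signatures, supplied by the following lemma. This lemma is a known consequence of the trace Paley--Wiener theorem (cf.\ \cite{Dat}), and we include the proof.

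\begin{lemma}\label{lemma:compact}
Assume $F$ is non-Archimedean. Let $\Phi:\mathcal{R}(G)\to\C$ be additive and supported on finitely many Bernstein components. Suppose that for every standard Levi subgroup $L$ and every irreducible representation $\pi$ of $L$, the function $\mu\mapsto\Phi(I(\pi,\mu))$ is constant on $\fa_{L,\C}^*$. Then there are finitely many compact open subgroups $K_j$, irreducible representations $\rho_j$ of $K_j$ and constants $a_j\in\C$, such that for all $V$ of finite length,
\begin{align}\label{eq:K-types}
\Phi(V)=\sum_ja_j\dim\Hom_{K_j}(\rho_j,V).
\end{align}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:compact}]
By \cite{BDK}, an additive map which is supported on finitely many components and is regular on the families $I(\pi,\mu)$ has the form $V\mapsto\tr V(\phi)$, with $\phi\in C_c^{\infty}(G)$. Take such a $\phi$ for $\Phi$.

Let $\phi_L$ be the constant term of $\phi$, so that $\tr\pi_{\mu}(\phi_L)=\Phi(I(\pi,\mu))$. Let $L^1$ be the common kernel of the unramified characters of $L$, and let $\phi_L'$ be the restriction of $\phi_L$ to the complement of $L^1$. Averaging over the unitary unramified characters and using the hypothesis, we obtain $\tr\pi(\phi_L')=0$ for all irreducible $\pi$. By Kazhdan's density theorem \cite{Kaz}, the regular semisimple orbital integrals of $\phi_L'$ vanish.

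Let $G_c$ be the union of the compact subgroups of $G$. It is open, closed and stable under conjugation. A regular semisimple element outside $G_c$ is conjugate to an elliptic element $\gamma$ of some standard Levi subgroup $L$. The centralizer of $\gamma$ meets $L^1$ in a compact group, hence $\gamma\notin L^1$. The orbital integral of $\phi$ at $\gamma$ is then a multiple of that of $\phi_L'$, and vanishes. By the Weyl integration formula, we may replace $\phi$ with its restriction to $G_c$.

Every element of $G_c$ lies in a compact open subgroup. Therefore $\phi$ is a finite sum of functions, each supported in a compact open subgroup, and \eqref{eq:K-types} follows.
\end{proof}

Given an expression \eqref{eq:K-types} and an invariant Hermitian form $B$ on $V$, possibly degenerate, define
\begin{align*}
\Phi(V,B)=\sum_ja_j(p_j-q_j),
\end{align*}
where $p_j$ and $q_j$ are the numbers of positive and negative squares of the form induced by $B$ on the finite-dimensional space $\Hom_{K_j}(\rho_j,V)$. We record three formal properties.
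\begin{enumerate}
\item[(S1)] $\Phi(V,B)$ is additive in orthogonal sums, and is unchanged if we divide $V$ by the radical of $B$. If $\pm B$ is positive definite, $\Phi(V,B)=\pm\Phi(V)$.
\item[(S2)] $\Phi(V,B)$ is a sum of terms $\Phi(J,B_J)$, where $J$ is an irreducible subquotient of $V$ and $B_J$ is a nonzero invariant Hermitian form on $J$.
\item[(S3)] Let $V_t=I(\pi,t\nu)$, and let $B_t$ be a real analytic family of invariant Hermitian forms on $V_t$, nondegenerate for $t\neq t_0$ near $t_0$. Then for such $t$,
\begin{align*}
\Phi(V_t,B_t)=\Phi(V_{t_0},B_{t_0})+\sum_{i\geq1}\sgn(t-t_0)^i\,\Phi(V^{(i)},B^{(i)}),
\end{align*}
where the $V^{(i)}$ are finitely many subquotients of the radical of $B_{t_0}$, and the $B^{(i)}$ are invariant Hermitian forms on them.
\end{enumerate}
Property (S1) is clear. For (S2), assume $B$ is nondegenerate and take an irreducible $J\subset V$. If $B|_J\neq0$, then $V=J\oplus J^{\perp}$. Otherwise, passing from $V$ to $J^{\perp}/J$ does not change the differences $p_j-q_j$. Now use induction on the length.

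Property (S3) is the signature formula for the Jantzen filtration (\cite{V84} Section~3). The $V^{(i)}$ are the graded pieces of this $G$-stable filtration. One applies the formula to each of the spaces $\Hom_{K_j}(\rho_j,V_t)$. These form an analytic vector bundle, being the images of an analytic family of idempotents on a fixed finite-dimensional space.

\begin{proof}[Proof of Theorem~\ref{theorem:sign}]
The form is Hermitian by (N2). First we reduce to the case of a dominant $\nu$. Choose $u\in W(L)$ such that $u\nu$ is dominant. The operator $A=\N(u^{-1},u\delta,u\nu)$ is defined by (N3), and its adjoint is $\N(u,\delta,-\nu)$. Thus by (N1),
\begin{align*}
\langle\N(uwu^{-1},u\delta,u\nu)f,f\rangle=\langle\N(w,\delta,\nu)Af,Af\rangle.
\end{align*}
The data $(uL,u\delta,u\nu,uwu^{-1})$ satisfy the hypotheses of the theorem, and it is enough to treat them. Henceforth $\nu$ is dominant.

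For $t\geq0$ put
\begin{align*}
V_t=I(\delta,t\nu),\qquad B_t(f,f')=\langle\N(w,\delta,t\nu)f,f'\rangle.
\end{align*}
By (N2)--(N4), this is an analytic family of invariant Hermitian forms, and the radical of $B_t$ is $I^0(\delta,t\nu)$. The radical is zero at $t=0$, and also outside a discrete set of $t$. We must show that $B_1$ takes a positive value.

The operator $\N(w,\delta,0)$ is a self-adjoint involution. Write $V_0=V^+\oplus V^-$ for its eigenspace decomposition, so that $\pm B_0$ is positive definite on $V^{\pm}$. The functional $\Omega^{\natural}(\delta,0)$ spans $\Wh(V_0)$, and by \eqref{eq:normalization} it vanishes on $V^-$. Therefore
\begin{align}\label{eq:generic is positive}
\dim\Wh(V^+)=1,\qquad\Wh(V^-)=0.
\end{align}

Assume $F$ is Archimedean. By \eqref{eq:generic is positive} and Lemma~\ref{lemma:lowest K-types}, $V^+$ contains a lowest $K$-type. It has multiplicity one, so on this $K$-type $B_t=b(t)B_0$ for a continuous real function $b$. The $K$-type never occurs in the radical, hence $b$ has no zeros and $b(1)>0$. This proves the theorem in this case.

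Assume $F$ is non-Archimedean and put $\kappa_0=c(\delta)$. Using Lemma~\ref{lemma:kappa}, define $\Phi:\mathcal{R}(G)\to\mathbb{Z}$ by its values on standard modules. If $I(T,\mu)$ belongs to the Bernstein component of $V_0$ and $c(T)=\kappa_0$, set
\begin{align*}
\Phi(I(T,\mu))=\dim\Wh(I(T,\mu)).
\end{align*}
On all other standard modules set $\Phi=0$.
\begin{claim}\label{claim:constant}
The map $\Phi$ satisfies the hypotheses of Lemma~\ref{lemma:compact}.
\end{claim}
Fix an expression \eqref{eq:K-types} for $\Phi$, so that $\Phi(V,B)$ is defined.
\begin{claim}\label{claim:vanishing}
Suppose $\kappa(J)>\kappa_0$ for every irreducible subquotient $J$ of $V$. Then $\Phi(V)=0$, and $\Phi(V,B)=0$ for every invariant Hermitian form $B$ on $V$.
\end{claim}
Granting the claims, we finish the proof. By Lemma~\ref{lemma:kappa} (1), Claim~\ref{claim:vanishing} applies to all subquotients of $I^0(\delta,t\nu)$. According to (S3), the function $t\mapsto\Phi(V_t,B_t)$ is then locally constant on $[0,1]$. The irreducible summands of $V_0$ are tempered, with $c=\kappa_0$. Hence by (S1) and \eqref{eq:generic is positive},
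\begin{align*}
\Phi(V_1,B_1)=\Phi(V_0,B_0)=\Phi(V^+)-\Phi(V^-)=1.
\end{align*}
If $B_1$ were negative semi-definite, (S1) and the two claims would give
\begin{align*}
\Phi(V_1,B_1)=-\Phi(V_1/I^0(\delta,\nu))=-\Phi(V_1)=-\Phi(V_0)=-1.
\end{align*}
Thus $B_1$ takes a positive value.

\begin{proof}[Proof of Claim~\ref{claim:constant}]
By definition $\Phi$ is supported on one component. Let $\pi$ be an irreducible representation of a standard Levi subgroup. Expanding $\pi$ in standard modules and inducing in stages, we may assume $\pi=T$ is tempered.

Fix $\mu$. The class of $I(T,\mu)$ in $\mathcal{R}(G)$ is unchanged when the inducing data are conjugated, so we may take $\re\mu$ to be dominant. Then $I(T,\mu)$ is a direct sum of standard modules $I(T',\re\mu)$, each with $c(T')=c(T)$. The dimension of $\Wh$ is additive on $\mathcal{R}(G)$. Therefore $\Phi(I(T,\mu))=\dim\Wh(I(T,\mu))$ if $c(T)=\kappa_0$ and $I(T,\mu)$ lies in the component of $V_0$, and otherwise $\Phi(I(T,\mu))=0$. These two conditions do not depend on $\mu$. By Rodier's hereditary theorem \cite{Ro}, neither does $\dim\Wh(I(T,\mu))$.
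\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:vanishing}]
The equality $\Phi(V)=0$ follows from Lemma~\ref{lemma:kappa} (3). For the second assertion, by (S2) we may assume $V=J(T,\mu)$ and $B\neq0$.

If $V$ is tempered, $B$ is definite and $\Phi(V,B)=\pm\Phi(V)=0$. In general we use descending induction on $c(T)$ within the Bernstein component of $V$. This is possible by Lemma~\ref{lemma:kappa} (2).

The representation $V$ is isomorphic to its Hermitian dual. By the uniqueness of Langlands data, there is an element $w_1\in W$ which takes the inducing parabolic subgroup to its opposite, such that $w_1T\cong T$ and $w_1\mu=-\mu$. The corresponding intertwining integral maps $I(T,t\mu)$ to $I(T,-t\mu)$ for all $t>0$. Its adjoint is the same operator, up to a constant independent of $t$. After rescaling, it therefore defines an analytic family of invariant Hermitian forms $B_t'$ on $I(T,t\mu)$, $t>0$. The radical of $B_t'$ is the kernel of the projection onto $J(T,t\mu)$, and we may assume that $B_1'$ induces $B$.

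By Lemma~\ref{lemma:kappa} (1), (S2) and the induction hypothesis, the sum over $i$ in (S3) vanishes at every $t_0>0$. Hence
\begin{align*}
\Phi(V,B)=\Phi(I(T,t\mu),B_t'),\qquad\forall t>0.
\end{align*}
The family $B_t'$ is meromorphic at $0$. Multiply it by a power of $t$ to make it analytic there; this does not change the signatures for $t>0$. Now (S3) at $t_0=0$ and (S2) express $\Phi(V,B)$ as a sum of terms $\Phi(J,B_J)$, where $J$ is an irreducible summand of $I(T,0)$. Each such $J$ is tempered and $\kappa(J)=c(T)>\kappa_0$, so all these terms vanish.
\end{proof}
This completes the proof of the theorem.
\end{proof}

\section{Inflation and poles}\label{section:inflation}
We return to the groups of Section~\ref{subsection:GSpin}. First let $F$ be a local field, $\tau$ be as in \eqref{eq:generic unitary} and $\chi$ be unitary. Let $L<M$ be the Levi subgroup determined by \eqref{eq:generic unitary}, and put
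\begin{align*}
\delta=\delta_1\otimes\cdots\otimes\delta_d\otimes\chi^{-1},\qquad e=(e_1,\ldots,e_d)\in\fa_L^*,\qquad\nu_s=e+s\varpi.
\end{align*}
Then $\sigma=I^M(\delta,e)$ and $\I(\tau,s)=I(\delta,\nu_s)$. Since $|e_i-e_j|<1$, the functionals $\Omega^{\natural,M}(\delta,\pm e)$ are defined and nonzero. Equip $\sigma$ with $\Omega^{\natural,M}(\delta,e)$. If $\Omega(\sigma,s\varpi)$ is the resulting Jacquet integral on $\I(\tau,s)$, then by \eqref{eq:local factor},
\begin{align}\label{eq:stages}
\Omega^{\natural}(\delta,\nu_s)=L(1+s,\tau,R\otimes\chi)\,\Omega(\sigma,s\varpi).
\end{align}
Define $\N(s)=\N(w_0,\delta,\nu_s)$, regarded as a map $I(\sigma,s\varpi)\to I(w_0\sigma,sw_0\varpi)$. It is characterized by
\begin{align}\label{eq:N(s)}
\Omega(w_0\sigma,sw_0\varpi)\circ\N(s)=\frac{L(1+s,\tau,R\otimes\chi)}{L(1-s,\tau^{\vee},R\otimes\chi^{-1})}\,\Omega(\sigma,s\varpi).
\end{align}
When $w_0M=M$ and $\tau$ is $\chi$-self-dual, the identification of $w_0\sigma$ with $\sigma$ makes it the operator appearing in \eqref{eq:inflated form}. For unramified data, $\N(s)$ takes the normalized unramified vector to the normalized unramified vector.

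The following proposition is of a standard kind; compare \cite{Kim2,LR}.
\begin{proposition}\label{proposition:holomorphic}
If $\re s\geq0$, then for every $w\in W(L)$ the operator $\N(w,\delta,\cdot)$ is holomorphic and nonzero at $\nu_s$. In particular $\N(s)$ is holomorphic and nonzero in $\re s\geq0$.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{proposition:holomorphic}]
By Lemma~\ref{lemma:nonzero} and (N1), it is enough to prove that the rank one factors are holomorphic. For the roots in $M$ this follows from (N3), because $e_i\geq e_j$ for $i<j$.

A root in $U_Q$ corresponds to a single factor $L(z)$ of \eqref{eq:local factor}, with $z=s+e_i+e_j$ for some $i\leq j$. In particular $\re z>-1$. Let $N(z)$ be the rank one operator, and let $N'(-z)$ be its inverse, which is again a normalized rank one operator. By (N3) we need only consider $-1<\re z<0$.

In this range $N'(-z)$ is holomorphic, its domain is a standard module and its image is the Langlands quotient. By \eqref{eq:normalization}, it pulls back the Jacquet integral to the Jacquet integral multiplied by $L^{\vee}(1-z)/L(1+z)$, where $L^{\vee}$ is the factor of the contragredient. This ratio is finite and nonzero, because $\re(1\pm z)>0$. Hence the Langlands quotient is generic. A standard module with a generic Langlands quotient is irreducible (\cite{V78,CSh,HM}). Thus $N'(-z)$ is invertible and $N(z)$ is holomorphic.
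\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:inflation}]
The form $\mathcal{B}_s$ is defined by Proposition~\ref{proposition:holomorphic}. We apply Theorem~\ref{theorem:sign} twice, first to $M$ and then to $G$.

There is an involution $w'$ of $\{1,\ldots,d\}$ such that $\delta_{w'(i)}\cong\delta_i$ and $e_{w'(i)}=-e_i$. Regard it as a block permutation in the Weyl group of $M$, and put
\begin{align*}
\jmath=\N^M(w',\delta,e):\sigma\to I^M(\delta,-e).
\end{align*}
By Theorem~\ref{theorem:sign}, the invariant Hermitian form $\langle\jmath x,y\rangle$ on $\sigma$ takes a positive value. Since $\sigma$ is irreducible and unitary, this form is positive definite. We may take it to be the inner product $(x,y)$. Then
\begin{align}\label{eq:form in stages}
\mathcal{B}_s(f,f')=\langle\Ind(\jmath)\,\N(s)f,f'\rangle,
\end{align}
where the pairing is between $I(\delta,-\nu_s)$ and $I(\delta,\nu_s)$.

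Since $\tau$ is $\chi$-self-dual, the multiset of pairs $(\delta_i,e_i)$ is also stable under $(\delta_i,e_i)\mapsto(\delta_i^{\vee}\otimes\chi^{-1},-e_i)$. Combining the two symmetries, we find an involution $\iota$ of $\{1,\ldots,d\}$ with
\begin{align*}
\delta_{\iota(i)}\cong\delta_i^{\vee}\otimes\chi^{-1},\qquad e_{\iota(i)}=e_i.
\end{align*}
Let $w$ be the signed permutation which permutes the blocks by $\iota$, reverses the order within each block and changes all $n$ signs. It belongs to $W(L)$; for $R=\wedge^2$ we use here that $n$ is even. Moreover $wL=L$, $w^2=1$, $w\delta\cong\delta$ and $w\nu_s=-\nu_s$.

We assert that
\begin{align}\label{eq:two operators}
\Ind(\jmath)\,\N(s)=\N(w,\delta,\nu_s).
\end{align}
Both sides are holomorphic families of intertwining operators in $\re s\geq0$, between representations which are irreducible for $s$ in general position. So it suffices to compare their effect on a Whittaker functional. The map $\jmath$ pulls $\Omega^{\natural,M}(\delta,-e)$ back to $\Omega^{\natural,M}(\delta,e)$, and \eqref{eq:local factor} is unchanged when $e$ is replaced by $-e$. Therefore
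\begin{align*}
\Omega^{\natural}(\delta,-\nu_s)\circ\Ind(\jmath)=L(1-s,\tau,R\otimes\chi)\,\Omega(\sigma,-s\varpi).
\end{align*}
By \eqref{eq:N(s)} and \eqref{eq:stages}, the composition of this functional with $\N(s)$ is $\Omega^{\natural}(\delta,\nu_s)$. Now \eqref{eq:two operators} follows from \eqref{eq:normalization}.

By \eqref{eq:form in stages} and \eqref{eq:two operators}, $\mathcal{B}_s$ is the form of Theorem~\ref{theorem:sign} for the data $(L,\delta,\nu_s,w)$. That theorem applies, by Proposition~\ref{proposition:holomorphic}.
\end{proof}

We pass to the global setting. Let $\tau$ and $\chi$ be as in Theorem~\ref{theorem:poles}, and fix a nontrivial character $\psi$ of $k\backslash\A$. Abbreviate $\Lambda_R(s)=\Lambda(s,\tau,R\otimes\chi)$. Let $E(f,s)$ be the Eisenstein series on $G(\A)$ attached to $\I(\tau,s)$, and let $\mathcal{M}(s)$ be the global intertwining operator attached to $w_0$. We use the following results of Langlands (\cite{MW} IV.1.10, IV.3.11--3.12).
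\begin{enumerate}
\item[(E1)] $E(f,s)$ is equal to the Eisenstein series formed from $\mathcal{M}(s)f$. In $\re s>0$, the series and $\mathcal{M}(s)$ have the same poles.
\item[(E2)] $\mathcal{M}(s)$ is holomorphic in $\re s>0$, unless $w_0M=M$ and $w_0\sigma\cong\sigma_{it\varpi}$ for some $t\in\R$.
\item[(E3)] If $w_0M=M$ and $w_0\sigma\cong\sigma$, the poles of $\mathcal{M}(s)$ in $\re s>0$ are real and simple. At such a pole $s_0$,
\begin{align*}
\langle\Res_{s=s_0}\mathcal{M}(s)f,f\rangle\geq0,\qquad\forall f.
\end{align*}
\end{enumerate}
In (E3), $w_0\sigma$ and $\sigma$ are the same space of cusp forms by multiplicity one, and the pairing is formed using the Petersson inner product. By the Maass--Selberg relations, the displayed quantity is a positive multiple of the square of the $L^2$-norm of $\Res_{s=s_0}E(f,s)$.

\begin{proposition}\label{proposition:residue}
In $\re s>0$, the function $\Lambda_R(s)$ and the operator $\mathcal{M}(s)$ have the same poles, with the same orders. If $\tau$ is $\chi$-self-dual, every such pole $s_0$ is real and simple, and
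\begin{align}\label{eq:positive residue}
\epsilon_R(1/2)^{-1}\Res_{s=s_0}\Lambda_R(s)>0.
\end{align}
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{proposition:residue}]
Identify $\sigma$ with $\otimes_v\sigma_v$, in such a way that the global Whittaker coefficient is the product of the local Whittaker functionals. Do the same for $w_0\sigma$. If $w_0\sigma\cong\sigma$ the two identifications coincide, because the local isomorphisms $w_0\sigma_v\cong\sigma_v$ match the functionals.

The operator $\mathcal{M}(s)$ is a product of local intertwining integrals. Hence there is a meromorphic function $m(s)$ such that for $f=\otimes_vf_v$,
\begin{align}\label{eq:global operator}
\mathcal{M}(s)f=m(s)\bigotimes_v\N_v(s)f_v.
\end{align}
We need $m(s)$ exactly, including its sign. The Whittaker coefficient of $E(f,s)$ is the product of the local Jacquet integrals (\cite{ShB} Chapter~7). It can be written as
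\begin{align*}
\Lambda_R(1+s)^{-1}\prod_vL(1+s,\tau_v,R\otimes\chi_v)\,\Omega(\sigma_v,s\varpi)(f_v),
\end{align*}
where almost all factors equal $1$. Apply the same formula to the series formed from $\mathcal{M}(s)f$. Comparing the results by means of (E1) and \eqref{eq:N(s)}, and then using \eqref{eq:functional equation}, we obtain
\begin{align}\label{eq:m(s)}
m(s)=\frac{\Lambda(1-s,\tau^{\vee},R\otimes\chi^{-1})}{\Lambda_R(1+s)}=\frac{\Lambda_R(s)}{\epsilon_R(s)\Lambda_R(1+s)}.
\end{align}
In $\re s>0$ the denominator is holomorphic and nonzero (Lemma~\ref{lemma:right of 1}), and so is each $\N_v(s)$ (Proposition~\ref{proposition:holomorphic}). This proves the first assertion.

Assume $\tau$ is $\chi$-self-dual and $s_0$ is a pole. By (E2) we have $w_0M=M$, and by (E3) the pole is real and simple. The Petersson inner product is a product of local inner products. Thus (E3) and \eqref{eq:global operator} imply
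\begin{align*}
\Res_{s=s_0}m(s)\cdot\prod_v\mathcal{B}_{s_0}(f_v,f_v)\geq0.
\end{align*}
Theorem~\ref{theorem:inflation} allows us to choose $f_v$ with $\mathcal{B}_{s_0}(f_v,f_v)>0$ at every place; at almost all places we take the unramified vector, for which this value is $1$. The residue of $m$ is nonzero, hence positive. Since $\Lambda_R(1+s_0)>0$, Inequality~\eqref{eq:positive residue} follows from \eqref{eq:m(s)}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:poles}]
In case (1), Proposition~\ref{proposition:residue} and (E2) show that $\Lambda_R(s)$ is holomorphic in $\re s>0$. The same applies to the pair $(\tau^{\vee},\chi^{-1})$. By \eqref{eq:functional equation}, $\Lambda_R$ is entire.

Now assume $\tau$ is $\chi$-self-dual. The functional equation becomes
\begin{align}\label{eq:self-dual equation}
\Lambda_R(s)=\epsilon_R(s)\Lambda_R(1-s).
\end{align}
Together with Lemma~\ref{lemma:right of 1} and Proposition~\ref{proposition:residue}, it shows that all poles of $\Lambda_R$ are simple and lie in $[0,1]$.

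By \eqref{eq:factorization}, the product $\Lambda_{\Sym^2}(s)\Lambda_{\wedge^2}(s)=\Lambda(s,\tau\times\tau^{\vee})$ has a simple pole at $s=1$. Hence exactly one factor, say $\Lambda_{R_0}$, has a pole there. Its residue is positive, because $\Lambda_{R_0}$ is positive on $(1,\infty)$. Then \eqref{eq:positive residue} gives $\epsilon_{R_0}(1/2)>0$. Applying \eqref{eq:self-dual equation} twice we see that $\epsilon_{R_0}(1/2)=\pm1$, so it equals $1$. The product of the two root numbers is the root number of $\Lambda(s,\tau\times\tau^{\vee})$, which is $1$. Therefore $\epsilon_R(1/2)=1$ for both choices of $R$, and $\epsilon_R(s)>0$ for all real $s$.

Suppose $\Lambda_R$ has a pole at some $s_0\in(0,1)$. By \eqref{eq:self-dual equation} it also has one at $1-s_0$, and
\begin{align*}
\Res_{s=s_0}\Lambda_R(s)=-\epsilon_R(s_0)\Res_{s=1-s_0}\Lambda_R(s).
\end{align*}
Both $s_0$ and $1-s_0$ are positive, so by \eqref{eq:positive residue} both residues are positive. This is a contradiction, also when $s_0=1/2$. Finally, by \eqref{eq:self-dual equation} there is a pole at $0$ if and only if there is one at $1$.
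\end{proof}

\begin{remark}
The irreducibility of $r_Q$ is used in \eqref{eq:m(s)}. For a general maximal parabolic subgroup the numerator of $m(s)$ contains further $L$-functions, evaluated at $2s,3s,\ldots$. Their signs inside the critical strip are not known, and we make no claim in those cases.
\end{remark}

\section{Applications to general spin groups}\label{section:GSpin}
The first application determines the poles of the Eisenstein series attached to cuspidal data on the Siegel parabolic subgroup. For split classical groups this was deduced in \cite{Gr} from \cite{Ar}.
\begin{corollary}\label{corollary:Eisenstein}
Let $\tau$ be $\chi$-self-dual. The series $E(f,s)$ on $G(\A)$ is holomorphic in $\re s>0$, except possibly for a simple pole at $s=1$. This pole occurs for some $f$ if and only if $\Lambda(s,\tau,R\otimes\chi)$ has a pole at $s=1$.
\end{corollary}
\begin{proof}[Proof of Corollary~\ref{corollary:Eisenstein}]
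Combine (E1), Proposition~\ref{proposition:residue} and Theorem~\ref{theorem:poles}.
\end{proof}

For the second, let $\pi$ be a globally generic unitary cuspidal automorphic representation of $\GSpin_{2m+1}(\A)$, with central character $\omega$. Asgari and Shahidi \cite{AS06,AS14} proved that $\pi$ transfers to an isobaric sum $\Pi=\tau_1\boxplus\cdots\boxplus\tau_d$ on $\GL_{2m}(\A)$. The $\tau_i$ are unitary, cuspidal, pairwise non-isomorphic and $\omega^{-1}$-self-dual, and each partial $L$-function $L^S(s,\tau_i,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$.

The adjoint representation of $\mathrm{GSp}_{2m}(\C)$ on $\mathfrak{sp}_{2m}(\C)$ is the symmetric square twisted by the inverse of the similitude character. Defining the local factors through $\Pi$, the completed adjoint $L$-function of $\pi$ is
\begin{align*}
\Lambda(s,\pi,\mathrm{Ad})=\prod_i\Lambda(s,\tau_i,\Sym^2\otimes\omega^{-1})\prod_{i<j}\Lambda(s,\tau_i\times\tau_j^{\vee}).
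\end{align*}
\begin{corollary}\label{corollary:adjoint}
The function $\Lambda(s,\pi,\mathrm{Ad})$ is entire.
\end{corollary}
\begin{proof}[Proof of Corollary~\ref{corollary:adjoint}]
For each $i$ the exterior square has the pole at $s=1$. By Theorem~\ref{theorem:poles}, $\Lambda(s,\tau_i,\Sym^2\otimes\omega^{-1})$ is entire. The function $\Lambda(s,\tau_i\times\tau_j^{\vee})$ is entire unless $\tau_i\cong\tau_j|\det|^{\sqrt{-1}t}$ for some real $t$ (\cite{MW89}, Appendice). Both representations are $\omega^{-1}$-self-dual, so comparing central characters gives $t=0$, and then $i=j$.
\end{proof}
For $m=2$ this is the $L$-function of degree $10$ of a globally generic cuspidal representation of $\mathrm{GSp}_4(\A)$, with an arbitrary unitary central character.

\end{document}
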